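\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\V}{\mathcal{V}}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title{Generic Density of Periodic Orbits of the Kepler Problem with a Rotating Force and of the Restricted Three-Body Problem with an Extended Primary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Poincar\'e conjectured that the motions of the restricted three-body problem can be approximated by periodic ones. In this paper we prove this for the planar circular problem when the perturbing primary is a light, nearly spherical rigid body with a generic mass distribution. Collision-free periodic orbits are then dense among all motions around the heavy primary, up to any prescribed energy below the first critical value. For arbitrary masses they are dense near the central primary, and in every open set of uniformly direct or retrograde motions. We also prove density near the center for the planar Kepler problem forced by a $C^\infty$-generic uniformly rotating potential. Only the potential is perturbed. The proof combines the volume property of embedded contact homology with a localization argument and a Holmgren-type theorem for invariant measures.
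\end{abstract}

\tableofcontents

\section{Introduction}

Periodic orbits owe much of their place in celestial mechanics to a conjecture of Poincar\'e \cite[\S 36]{Poincare}. He proposed that a given solution can be followed, as closely and for as long as one wishes, by a periodic solution. For the bounded motions of the restricted three-body problem this means that periodic orbits should be dense.

Seen from one of the primaries, the restricted problem is a time-periodically forced Kepler problem
\begin{equation}\label{eq:forced}
\ddot Q=-\frac{Q}{|Q|^3}+\nabla_Q U(Q,t).
\end{equation}
Periodic solutions of \eqref{eq:forced}, with collisions regularized, were found in \cite{BOZ} and \cite{BOV}. Zhao \cite{Zhao} proved that infinitely many of them accumulate at the center, for every smooth $U$ and in every dimension. Here we allow all multiples of the period of the forcing, and ask whether periodic solutions approximate \emph{every} motion.

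We consider the planar problem with a uniformly rotating force,
\[
U(Q,t)=-W(e^{-it}Q),\qquad W\in C^\infty(D),\qquad D=\{q\in\C:|q|\le R\}.
\]
This class contains the circular restricted problem. In the variables $q=e^{-it}Q$, $p=e^{-it}\dot Q$ the system is autonomous, with Hamiltonian
\begin{equation}\label{eq:H}
H_W=\frac{|p|^2}{2}-\frac1{|q|}-G+W(q),\qquad G=q\times p:=\operatorname{Im}(\bar qp).
\end{equation}
We set
\[
\mathcal R(W,E_0)=\{(q,p):0<|q|<R,\ H_W(q,p)<E_0\}.
\]
An initial condition at $t=0$ is called \emph{periodic} if the corresponding solution of \eqref{eq:forced} has no collision and has period $2\pi n$ for some integer $n\ge1$. Such a solution is periodic in both the fixed and the rotating frame. A property is \emph{generic} if it holds on a residual set.

Several results point towards density. For small mass ratios, G\'omez and Llibre \cite{GL} deduced from KAM theory that the bounded orbits outside the closure of the periodic ones have small measure. Long periodic orbits and invariant tori near a primary were obtained in \cite{Conley}, \cite{Kummer}, \cite{CL}. These methods leave open what happens in the gaps between the tori.

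Closing lemmas do reach the gaps. Pugh and Robinson \cite{PR} proved density for $C^2$-generic Hamiltonians, and Irie \cite{Irie} proved it for $C^\infty$-generic Reeb flows in dimension three. Their perturbations are localized in phase space. They depend on the momenta, so the perturbed equation is no longer of the form \eqref{eq:forced}. For perturbations depending on the position only, Rifford \cite{Rifford} closed geodesics in the $C^1$-topology, and \cite{Irie}, \cite{LS}, \cite{LL} give $C^\infty$-generic density and equidistribution of closed geodesics in the configuration surface.

Our first result gives density in phase space by perturbing the potential alone.

\begin{thm}\label{thm:kepler}
For generic $W\in C^\infty(D)$ there is a number $E_*$ such that the periodic initial conditions are dense in $\mathcal R(W,E_*)$.
\end{thm}

The proof does not need compactly supported perturbations. In the restricted problem we can therefore stay entirely within Newtonian gravitation. Let the central primary have mass $1$. Let the other primary, the \emph{companion}, have mass $m>0$ and lie at distance $\ell=(1+m)^{1/3}$, so that the angular velocity is $1$. Let $E_1(m)$ be the first critical energy, and let $R$ be the distance from the center to the Lagrange point between the primaries.

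We regard the companion as a rigid body in synchronous rotation. It fills a closed ball $\mathcal B\subset\R^3$ centered at $(\ell,0,0)$ and disjoint from $D$, and its density is $m/|\mathcal B|+\rho$. Fix any $k\ge1$. We take $\rho$ in the Banach space $\F_k$ of continuous functions on $\mathcal B$ which are even in $y_3$ and satisfy
\begin{equation}\label{eq:moments}
\int\frac{y}{|y|^3}\,\rho\,dy=0,\qquad \int P\rho\,dy=0\quad\text{for all polynomials $P$ of degree $\le k$}.
\end{equation}
The circular motion of the primaries is then still an exact solution (Appendix \ref{app:B}). A massless particle in their plane obeys \eqref{eq:H} with
\begin{equation}\label{eq:Wrho}
W_\rho(q)=-\frac{m}{|q-\ell|}+\frac{m\operatorname{Re}q}{\ell^2}-\int_{\mathcal B}\frac{\rho(y)}{|q-y|}\,dy.
\end{equation}
The classical problem is the case $\rho=0$.

\begin{thm}\label{thm:r3bp}
There is a constant $m_0>0$ with the following property. Let $m>0$ and $E_0<E_1(m)$. For generic $\rho$ in a neighborhood of $0$ in $\F_k$, the periodic initial conditions are dense
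\begin{itemize}
\item[(a)] in the whole of $\mathcal R(W_\rho,E_0)$, if $m<m_0$;
\item[(b)] in $\mathcal R(W_\rho,E_*)$ for some $E_*\le E_0$, whatever $m$ is;
\item[(c)] in every open subset of $\mathcal R(W_\rho,E_0)$ consisting of motions with $\inf_t|G|>0$, whatever $m$ is.
\end{itemize}
\end{thm}

Part (a) is Poincar\'e's conjecture for the motions confined around the Sun in the Sun--Jupiter model with a sufficiently light Jupiter of generic internal structure. The theorem does not decide the single case $\rho=0$. For larger masses it does not cover the motions of higher energy which change their sense of revolution. The elliptic and spatial problems are also left open, since we need a three-dimensional energy manifold.

The argument runs as follows. Suppose that an open set stays free of periodic orbits when $W$ varies. The volume property of embedded contact homology \cite{CGHR} then produces an invariant measure which avoids this set, but has the same projection to the $q$-plane as the Liouville measure. This step follows the equidistribution method of Marques, Neves and Song \cite{MNS} and Irie \cite{Irie2}. We must show that the difference $u$ of the two measures vanishes.

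For geodesic flows, measures which are even in the velocity have been recovered from their projections by Flaminio \cite{Flaminio}; see also \cite{Han}. The Coriolis force destroys the symmetry under reversal of the velocity, and we argue differently. We first confine $u$ to a region which traps the given open set. We then show, for analytic $W$, that over an extremal point of its projection the support of $u$ must contain two opposite velocities. A direct or a retrograde region cannot accommodate such a pair. For the orbits passing close to collision we exclude it by a finer estimate, in which the rotation of the frame is the decisive term. KAM theory is used only to trap orbits, and we need no information on the dynamics between the tori.

Section \ref{sec:reg} regularizes the problem. Section \ref{sec:loc} reduces density to a uniqueness property of invariant measures, which is studied in Section \ref{sec:holm} and, near the center, in Section \ref{sec:center}. The theorems are proved in Section \ref{sec:proofs}. Appendix \ref{app:A} contains the input from embedded contact homology, and Appendix \ref{app:B} the facts about the potentials \eqref{eq:Wrho}.

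\section{Regularization of the Forced Kepler Problem in the Rotating Frame}\label{sec:reg}

\subsection{Levi-Civita Regularization}

Let $v=\dot q=p-iq$ and $r=|q|$. On the level $\{H_W=E\}$ we have
\begin{equation}\label{eq:motion}
|v|^2=2\Omega(q),\qquad \dot v=\nabla\Omega-2iv,\qquad \Omega:=E+\frac1r+\frac{r^2}2-W.
\end{equation}
Consequently
\begin{equation}\label{eq:GV}
G=q\times v+r^2,\qquad \frac12\frac{d^2}{dt^2}r^2=|v|^2+r\,\partial_r\Omega+2\,q\times v.
\end{equation}
The involution $\sigma(q,v)=(q,-v)$ preserves the level. It does not map orbits to orbits.

The Levi-Civita substitution $q=z^2$, $p=w/(2\bar z)$ is symplectic. It gives $G=\frac12z\times w$ and
\[
K:=|q|(H_W-E)=\frac{|w|^2}8-1+|z|^2\bigl(W(z^2)-G-E\bigr).
\]
We regard $K$ as a smooth function on
\[
M=\{(z,w)\in\C^2\setminus\{0\}:|z|^2\le R\}/\pm1,
\]
and write $\Sigma=\Sigma_{W,E}=\{K=0\}$ and $\pr(z,w)=z^2$. Orbits and invariant measures on $\Sigma$ are those of the Hamiltonian vector field $X_K$. Away from the collision circle $C=\Sigma\cap\{z=0\}$ this field equals $|q|X_{H_W}$. On $C$ it has $z'=w/4\neq0$. The translates of $C$ by short times are thus disjoint, and every finite invariant measure vanishes on $C$.

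Let $Z=\frac12(z\partial_z+w\partial_w)$ be the radial Liouville field, and $\lambda=\frac12\operatorname{Re}(\bar w\,dz-\bar z\,dw)$. We call $(W,E)$ \emph{admissible} if
\[
\Omega<0\ \text{on }\partial D,\qquad \partial_r\Omega<0\ \text{on }\{\Omega\ge0\},\qquad ZK>0\ \text{on }\Sigma.
\]
These conditions are $C^1$-open. They imply that each ray meets $\Sigma$ exactly once, since along a ray $K$ starts at $-1$, ends positive, and crosses zero only upwards. We identify all such hypersurfaces radially with $Y=\R P^3$. Since $\lambda(X_K)=ZK$, the form $\lambda|_\Sigma$ is a contact form with Reeb field $X_K/ZK$.

\subsection{Families of Potentials}

A \emph{rich family} is a continuous affine map $a\mapsto W_a$ from a separable Fr\'echet space $\F$ to $C^\infty(D)$, with linear part $b\mapsto V_b$, such that:
\begin{itemize}
\item[(F1)] every smooth function on $D$ vanishing near $0$ is a $C^1$-limit of functions $V_b$;
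\item[(F2)] $W_a$ is real analytic in the interior of $D$ for a dense set of $a$.
\end{itemize}
The identity map of $C^\infty(D)$ is a rich family. So is \eqref{eq:Wrho}, by Lemma \ref{lem:rich}. From now on a rich family is fixed. When $E$ is understood we write $K_a$ and $\Sigma_a$.

\section{Localization in Phase Space}\label{sec:loc}

A closed set $N\subset M$ is a \emph{uniqueness set} for $(W,E)$ if there is no nonzero finite signed invariant measure $u$ with
\[
\supp u\subset\Sigma_{W,E}\cap N,\qquad \pr_*u=0.
\]
We denote by $\Inv_a(N)$ the closed set of points of $\Sigma_a$ whose whole orbit lies in $N$.

\begin{prop}\label{prop:loc}
Fix $E$, and let $\OO\subset\F$ be an open set on which $(W_a,E)$ is admissible. Suppose that $N$ is a uniqueness set for a dense set of $a\in\OO$. Then for generic $a\in\OO$ the closed orbits are dense in the interior of $\Inv_a(N)$ in $\Sigma_a$.
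\end{prop}

\begin{proof}
For a nonempty open set $B\subset Y$, let $\mathcal E$ be the set of $a\in\OO$ such that $B\subset\Inv_a(N)$ and no closed orbit meets $B$. As $Y$ has a countable basis, it suffices to show that $\mathcal E$ is nowhere dense. Suppose that it is dense in an open set $\V$, and choose $a\in\V$ for which $N$ is a uniqueness set.

Let $\mathcal T$ be the space of functions
\[
h=|q|V_b(q)+h',\qquad b\in\F,\quad h'\in C_c^\infty(M\setminus N).
\]
The term $h'$ is not a potential, but it does not affect the orbits through $B$. Indeed, for small $s$ choose $a_j\in\mathcal E$ tending to $a+sb$. Then $K_{a_j}+sh'$ tends to $K_a+sh$. It agrees with $K_{a_j}$ near $N$, and its zero set is a radial graph. Hence its orbits through $B$ are those of $K_{a_j}$, and none of them is closed. Proposition \ref{prop:A} therefore applies to the contact forms $e^{f_s}\lambda|_{\Sigma_a}$ of the hypersurfaces $\{K_a+sh=0\}$. Here $f_0=0$ and $\partial_sf_s|_{s=0}=-h/ZK_a$.

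Division by $ZK_a$ turns Reeb-invariant measures into $X_{K_a}$-invariant ones. Every nonzero positive invariant measure $\mu$ has $\int|q|\,d\mu>0$, and we normalize this integral to be $1$. Let $\mu_0$ be the normalized measure obtained from the contact volume. Let $\mathcal P$ be the compact convex set of normalized positive invariant measures with $\mu(B)=0$. The derivative of the contact volume at $s=0$ is a negative multiple of $\int h\,d\mu_0$. Thus Proposition \ref{prop:A} gives
\begin{equation}\label{eq:sep}
\int h\,d\mu_0<0\quad\Longrightarrow\quad\int h\,d\mu\le0\ \text{ for some }\mu\in\mathcal P.
\end{equation}
By compactness, \eqref{eq:sep} holds for all $h$ in the closure $\overline{\mathcal T}\subset C^0(\Sigma_a)$. By (F1) this closure contains every continuous function of $q$ vanishing at $0$, and in particular $|q|$.

It follows that some $\mu\in\mathcal P$ agrees with $\mu_0$ on $\overline{\mathcal T}$. Otherwise the Hahn--Banach theorem would give $h\in\overline{\mathcal T}$ and $c\in\R$ with $\int h\,d\mu_0<c<\int h\,d\mu$ for all $\mu\in\mathcal P$, and $h-c|q|$ would violate \eqref{eq:sep}.

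The invariant measure $u=\mu-\mu_0$ annihilates all $h'$, so it is supported in $N$. Its projection vanishes off the origin, and has no atom at the origin because $u$ vanishes on $C$. Finally $u(B)<0$. This contradicts the choice of $a$.
\end{proof}

We call an admissible pair $(W,E)$ \emph{decomposable} if there are finitely many closed sets $N_j\subset M$ such that, for all $W'$ in a neighborhood of $W$:
\begin{itemize}
\item every orbit on $\Sigma_{W',E}$ lies in one of the $N_j$;
\item each $N_j$ is a uniqueness set for $(W',E)$ whenever $W'$ is analytic.
\end{itemize}

\begin{cor}\label{cor:dec}
If $(W_a,E)$ is decomposable for all $a$ in an open set $\OO$, then the closed orbits are dense in $\Sigma_a$ for generic $a\in\OO$.
\end{cor}

\begin{proof}
Cover $\OO$ by countably many open sets on each of which the $N_j$ can be kept fixed, and apply Proposition \ref{prop:loc}, using (F2). The closed sets $\Inv_a(N_j)$ cover $\Sigma_a$, so the union of their interiors is dense.
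\end{proof}

\section{Invariant Measures with Vanishing Projection}\label{sec:holm}

In this section $(W,E)$ is admissible and $W$ is analytic.

\subsection{A Support Theorem}

The next statement is in the spirit of the support theorems for analytic Radon transforms \cite{BQ}. We prove it by Holmgren's duality, solving the adjoint equation by Ovsyannikov's method \cite{Ov}.

\begin{prop}\label{prop:holm}
Let $u$ be a finite signed invariant measure on $\Sigma$ with $\pr_*u=0$, and let $x_0=(q_0,v_0)\in\supp u$ with $q_0\neq0$. Let $\psi$ be real analytic near $q_0$, with $d\psi(q_0)\ne0$. If the restriction of $\psi$ to $\pr(\supp u)$ has a local minimum at $q_0$, then
\[
d\psi(v_0)=0\qquad\text{and}\qquad\sigma x_0\in\supp u.
\]
\end{prop}

\begin{proof}
The set $S=\supp u$ is compact and invariant. Hence every point of $S$ over $q_0$ has velocity in $\ker d\psi$, and equals $x_0$ or $\sigma x_0$. Suppose that $\sigma x_0\notin S$. Then $v_0\neq0$, and $x_0$ is the only point of $S$ over $q_0$.

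Put $\xi=\psi-\psi(q_0)+|q-q_0|^2$. On a small closed disc $D'$ around $q_0$ we have $\xi\ge|q-q_0|^2$ at the points of $\pr S$. Therefore the sets
\[
S_\epsilon=\{x\in S:\pr x\in D',\ \xi<\epsilon\}
\]
are open in $S$ for small $\epsilon$, and shrink to $x_0$ as $\epsilon\to0$.

Complete $\xi$ to analytic coordinates $(\xi,\eta)$ centered at $q_0$, and let $y=X_K\xi=|q|\,d\xi(v)$. On the circle of velocities over $q_0$, the function $y$ has a simple zero at $v_0$. So $(\xi,\eta,y)$ are analytic coordinates on $\Sigma$ centered at $x_0$, in which
\[
X_K=y\,\partial_\xi+\mathcal L,\qquad\mathcal L=A_1\partial_\eta+A_2\partial_y.
\]
Choose $\delta>0$ such that $A_1,A_2$ are bounded and holomorphic for $|\xi|,|\eta|,|y|<2\delta$. Define
\[
\mathcal Df=\frac{f-f|_{y=0}}{y}.
\]
Let $\|\cdot\|_s$ be the supremum norm on $\{|\eta|,|y|<s\}$. The Schwarz lemma and Cauchy's estimate give, uniformly in $\xi$,
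\[
\|\mathcal D\mathcal Lf\|_{s'}\le\frac{C_1\delta}{s-s'}\|f\|_s,\qquad\delta\le s'<s\le2\delta.
\]

Let $h(\xi,\eta,y)$ be a polynomial, and set
\[
F_0=\int_\epsilon^\xi\mathcal Dh\,d\xi',\qquad F_{n+1}=-\int_\epsilon^\xi\mathcal D\mathcal LF_n\,d\xi'.
\]
Decreasing the radius from $2\delta$ to $\delta$ in $n$ equal steps, we get
\[
\|F_n\|_\delta\le C_h\,(C_1n)^n\,\frac{|\xi-\epsilon|^{n+1}}{(n+1)!},
\]
where only $C_h$ depends on $h$. We can thus fix a small $\epsilon$, \emph{independent of $h$}, such that $F=\sum F_n$ converges uniformly on $\{|\xi-\epsilon|<2\epsilon,\ |\eta|,|y|<\delta\}$, and such that this set contains $\overline{S_\epsilon}$. The sum vanishes on $\{\xi=\epsilon\}$ and solves $\partial_\xi F=\mathcal D(h-\mathcal LF)$. Multiplying by $y$ we obtain
\begin{equation}\label{eq:adj}
X_KF=h-\varphi,\qquad\varphi:=(h-\mathcal LF)|_{y=0}.
\end{equation}
The function $\varphi$ depends on $q$ only. Since $\pr_*u=0$, we have $\int_{S_\epsilon}\varphi\,du=0$.

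Let $\chi_j(\xi)$ be smooth cutoffs, equal to $1$ for $\xi\le\epsilon-2/j$ and to $0$ for $\xi\ge\epsilon-1/j$, with $|\chi_j'|\le2j$. The function $\chi_jF$ has compact support in $S_\epsilon$, so invariance gives $\int_{S_\epsilon}X_K(\chi_jF)\,du=0$. As $F=O(\epsilon-\xi)$, the functions $y\chi_j'F$ are uniformly bounded, and they tend to zero pointwise. Hence $\int_{S_\epsilon}X_KF\,du=0$.

Now \eqref{eq:adj} gives $\int_{S_\epsilon}h\,du=0$ for every polynomial $h$. So $u$ vanishes on $S_\epsilon$, which contradicts $x_0\in\supp u$.
\end{proof}

\subsection{Direct and Retrograde Motions}

\begin{prop}\label{prop:dr}
The following are uniqueness sets:
\begin{itemize}
\item[(i)] $\{G\ge\delta\}$, for every $\delta>0$;
\item[(ii)] $\{G\le r_0^2\}$, if $r_0\ge0$ and all local maxima of $|q|$ along orbits exceed $r_0$. In particular $\{G\le0\}$ is always a uniqueness set.
\end{itemize}
\end{prop}

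\begin{proof}
Suppose that $u\neq0$ is invariant, is supported in the given set, and has $\pr_*u=0$.

(i) Since $G=0$ on $C$, the minimum $r$ of $|q|$ on $\supp u$ is positive. By Proposition \ref{prop:holm} with $\psi=|q|$, the support contains a point with $|q|=r$ and $q\times v=-r|v|$. There $G=r(r-|v|)>0$, so $|v|<r$. By \eqref{eq:GV},
\[
\frac12\frac{d^2}{dt^2}|q|^2=|v|(|v|-2r)+r\,\partial_r\Omega<0.
\]
The orbit of this point enters $\{|q|<r\}$, a contradiction.

(ii) The maximum $r$ of $|q|$ on $\supp u$ exceeds $r_0$. By Proposition \ref{prop:holm} with $\psi=-|q|$, the support contains a point with $G=r^2+r|v|>r_0^2$, a contradiction.
\end{proof}

\section{Rescaling near the Center}\label{sec:center}

The sets in Proposition \ref{prop:dr} overlap in the slab $0<G\le r_0^2$. A persistent invariant torus separating the two sides of this slab would make $(W,E)$ decomposable. As $E\to-\infty$, however, the slab can be much thinner than the oscillations of $G$. The orbits close to collision then need their own argument.

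\begin{prop}\label{prop:center}
If $\Delta W(0)\neq-4$, there is $E_*$ such that $(W,E)$ is admissible and decomposable for all $E<E_*$. The number $E_*$ depends only on upper bounds for $R$, $\sup_D|W|$, $|4+\Delta W(0)|^{-1}$, and finitely many derivatives of $W$ on a fixed neighborhood of $0$.
\end{prop}

As $E\to-\infty$ the region $\{\Omega\ge0\}$ shrinks to the origin, and $G=O(r^{1/2})$ on $\Sigma$. Admissibility follows from $\partial_r\Omega=-r^{-2}+O(1)$ and $ZK=1-rG+r^2\partial_rW$.

Shifting $E$, we assume that $W(0)=0$. We use the square root $\kappa$ of the semi-major axis as a small parameter, in the manner of \cite{Zhao}. Put $E=-1/(2\kappa^2)$, and replace $(z,w)$ by $(\kappa z,w)$. This change is conformally symplectic. For the rest of this section $z,q,p,G$ denote the rescaled quantities. Then
\begin{equation}\label{eq:Kres}
K=L-1-\kappa^3|z|^2G+\kappa^2|z|^2W(\kappa^2z^2),\qquad L:=\frac{|w|^2}8+\frac{|z|^2}2,
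\end{equation}
and $\Sigma$ tends to $\{L=1\}$. We work on a fixed shell around this hypersurface. Estimates $O(\kappa^j)$ for functions and maps hold in any prescribed $C^n$-norm.

\subsection{A Normal Form}

Write $z=\alpha+\beta$ and $w=2i(\alpha-\beta)$. Then
\[
L=|\alpha|^2+|\beta|^2,\qquad G=|\alpha|^2-|\beta|^2.
\]
The flows of $L$ and $G$ commute and are $2\pi$-periodic modulo $\pm1$, so $L,G$ are action variables where $|G|<L$. The flow of $G$ rotates $q$. The flow of $L$ is $(\alpha,\beta)\mapsto(e^{is/2}\alpha,e^{-is/2}\beta)$. With $A=2\alpha\beta$, the averages along the latter flow are
\begin{equation}\label{eq:avg}
\langle|z|^2\rangle=L,\qquad\langle|z|^2z^2\rangle=\tfrac32LA,\qquad\langle|z|^6\rangle=\tfrac12L(5L^2-3G^2).
\end{equation}
The group $SU(2)$ acts symplectically on $(\alpha,\bar\beta)$. It preserves $L$ and induces all rotations of the vector $(G,A)\in\R\times\C$.

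\begin{lemma}\label{lem:nf}
There is a symplectic map $\Phi=\mathrm{id}+O(\kappa)$ with $K\circ\Phi=\bar K+O(\kappa^{15})$. Here $\bar K$ is invariant under the flows of $L$ and $G$, and for a constant $\nu=1+O(\kappa^2)$,
\[
\bar K=L-1-\kappa^3\nu LG+\kappa^6\Bigl(\frac{\Delta W(0)}8L(5L^2-3G^2)-\frac12LG^2\Bigr)+O(\kappa^7).
\]
\end{lemma}

\begin{proof}
Let $W^{(1)},W^{(2)}$ be the linear and quadratic Taylor terms of $W$. Define $c(G)$ by $e^{-4c}=1-2\kappa^3G$. The time-one map of $c(G)\operatorname{Re}(\bar zw)$ is $(z,w)\mapsto(e^cz,e^{-c}w)$ followed by a rotation. It is $\mathrm{id}+O(\kappa^3)$, and it transforms \eqref{eq:Kres} into
\[
L\sqrt{1-2\kappa^3G}-1+\kappa^4|z|^2W^{(1)}(z^2)+\kappa^6|z|^2W^{(2)}(z^2)+O(\kappa^7).
\]

Recall that if a function $J$ has a periodic flow, then every smooth function differs from its average along this flow by a Poisson bracket $\{J,F\}$. We apply this first with $J=L$. A term of order $\kappa^j$, $j\ge4$, is replaced by its average by means of a Hamiltonian map $\mathrm{id}+O(\kappa^j)$, which creates terms of order $\kappa^{j+3}$. After finitely many steps the Hamiltonian commutes with $L$ up to $O(\kappa^{15})$. By \eqref{eq:avg} it equals
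\[
L-1-\kappa^3L\Bigl(G-\tfrac32\kappa W^{(1)}(A)\Bigr)+\kappa^6\Bigl(\langle|z|^2W^{(2)}(z^2)\rangle-\tfrac12LG^2\Bigr)+O(\kappa^7).
\]
An element $\mathrm{id}+O(\kappa)$ of $SU(2)$ turns the first bracket into $\nu G$, where $\nu^2=1+\frac94\kappa^2|\nabla W(0)|^2$. It changes the other terms by $O(\kappa^7)$.

Finally we average along the flow of $G$, using functions $F$ which commute with $L$. For these $\{LG,F\}=L\{G,F\}$. A term of order $\kappa^j$, $j\ge6$, is thus replaced by its average by means of a map $\mathrm{id}+O(\kappa^{j-3})$, and the new terms are again $O(\kappa^{j+3})$. The rotational average of $W^{(2)}$ is $\frac14\Delta W(0)|q|^2$, so \eqref{eq:avg} gives the stated formula.
\end{proof}

\subsection{Trapping of Orbits}

We use Moser's small twist theorem \cite{Moser}, \cite{Herman} in the following form. There are $\epsilon_0>0$ and an integer $n_0$ such that, for all $\omega\in\R$ and $0<|\delta|\le1$, every exact area-preserving smooth embedding
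\[
(\theta,y)\mapsto(\theta+\omega+\delta y+f_1,\ y+f_2),\qquad\|f_1\|_{C^{n_0}}+\|f_2\|_{C^{n_0}}\le\epsilon_0|\delta|,
\]
of $S^1\times[0,1]$ into $S^1\times\R$ has an invariant graph over $S^1$.

Let $l,\theta$ be angles conjugate to $L,G$. For $|G|\le\frac12$ the level $\{K\circ\Phi=0\}$ is a graph $L=\Lambda(G)+O(\kappa^{15})$, where
\[
\Lambda=1+\kappa^3\nu G+\kappa^6\Bigl(\frac32G^2-\frac{\Delta W(0)}8(5-3G^2)\Bigr)+O(\kappa^7).
\]
With $l$ as time, the motion of $(\theta,G)$ on this level is Hamiltonian. The return map to $\{l=0\}$ is therefore exact, and it equals $(\theta-2\pi\Lambda'(G),G)+O(\kappa^{15})$. On a strip $G=g+\kappa^4y$, $0\le y\le1$, it reads
\[
(\theta,y)\mapsto\Bigl(\theta-2\pi\Lambda'(g)-\frac{3\pi}2\bigl(4+\Delta W(0)\bigr)\kappa^{10}y,\ y\Bigr)+O(\kappa^{11}).
\]
For small $\kappa$, every such strip thus contains an invariant graph.

Let $\tilde G=G\circ\Phi^{-1}=G+O(\kappa)$. An orbit on which $\tilde G$ takes a value $g\in[-\frac14,\frac14]$ satisfies $|\tilde G-g|\le3\kappa^4$ for all time. Hence every orbit lies in $\{G\ge\frac18\}$, in $\{G\le0\}$, or in one of finitely many closed subsets
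\[
N_j=\{|\tilde G-j\kappa^4|\le4\kappa^4\},\qquad j\in\mathbb Z,
\]
of the shell. Since $\tilde G-G$ has Lipschitz constant $O(\kappa)$,
\begin{equation}\label{eq:thin}
|G(x)-G(x')|\le8\kappa^4+O(\kappa)\operatorname{dist}(x,x')\qquad\text{for }x,x'\in N_j.
\end{equation}
The distance is the Euclidean one in $(z,w)$, modulo $\pm1$.

For fixed $\kappa$, any $W'$ close enough to $W$ changes $K$ by $O(\kappa^{15})$. The same $\Phi$ and the same sets then serve for $W'$, and the estimates below hold for $W'$ as well. By Proposition \ref{prop:dr}, the next lemma completes the proof of Proposition \ref{prop:center}.

\subsection{Uniqueness Close to Collision}

\begin{lemma}
For small $\kappa$ and an analytic potential, each $N_j$ is a uniqueness set.
\end{lemma}

\begin{proof}
The rescaled velocity is $v=p-i\kappa^3q$. On $\Sigma$ we have
\begin{equation}\label{eq:resc}
G=q\times v+\kappa^3|q|^2,\qquad|v|^2=2\Omega(q)=\frac2{|q|}-1+O(\kappa^4),
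\end{equation}
with $\Omega$ rescaled accordingly, and
\[
\sigma(z,w)=(-z,\ w-4i\kappa^3|z|^2z)\quad\text{modulo }\pm1.
\]
Suppose that $u\ne0$ is invariant, with $\pr_*u=0$ and $S=\supp u\subset N_j$. We find three points of $S$ in turn.

\emph{A point very close to collision.} Let $x_0=(z_0,w_0)$ minimize $|q|$ on $S$, and let $r=|z_0|^2$. We claim that $z_0=O(\kappa^4)$, and may assume $r>0$. The flow is close to that of $L$, along which the average of $|q|$ is $1$. Thus $r\le1+o(1)$, and \eqref{eq:resc} gives $r^{1/2}|v|\ge\frac12$ at $x_0$. By Proposition \ref{prop:holm}, $v\perp q$ at $x_0$ and $\sigma x_0\in S$. As $\operatorname{dist}(x_0,\sigma x_0)\le3|z_0|$, we get from \eqref{eq:thin}
\[
|z_0|\le2r|v|=|G(x_0)-G(\sigma x_0)|\le8\kappa^4+O(\kappa)|z_0|.
\]
This proves the claim. In particular $G(x_0)=\frac12z_0\times w_0=O(\kappa^4)$.

\emph{The next apocenter.} Let $x_1=(q_1,v_1)\in S$ maximize $|q|$ on the orbit segment of duration $2\pi$ starting at $x_0$. Along this segment $|q|=2\sin^2(s/2)+o(1)$, so $|q_1|=2+o(1)$ and $v_1\perp q_1$. Only the last term of \eqref{eq:Kres} fails to commute with $G$, and it is $O(\kappa^4)$. Hence $G(x_1)=O(\kappa^4)$, and \eqref{eq:resc} gives $v_1=O(\kappa^3)$.

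\emph{An extremal point near this apocenter.} Let $x_2=(q_2,v_2)$ minimize on $S$ the function
\[
\psi(q)=2\Omega(q)+|q-q_1|^2,
\]
which is analytic for $q\ne0$ and tends to $+\infty$ at $0$. Then $|v_2|^2+|q_2-q_1|^2\le|v_1|^2=O(\kappa^6)$, and $|\nabla\psi(q_2)|=\frac12+o(1)$. Proposition \ref{prop:holm} gives $\sigma x_2\in S$. Both $x_2$ and $\sigma x_2$ lie within $O(\kappa^3)$ of $x_1$. By \eqref{eq:thin}, the function $G$ is $O(\kappa^4)$ at both points. But \eqref{eq:resc} gives
\[
G(x_2)+G(\sigma x_2)=2\kappa^3|q_2|^2=(8+o(1))\kappa^3,
\]
which is a contradiction for small $\kappa$.
\end{proof}

\section{Removal of Collisions and Proofs of Theorems \ref{thm:kepler} and \ref{thm:r3bp}}\label{sec:proofs}

\subsection{From Closed Orbits to Periodic Solutions}

We return to the original variables. Let $\OO\subset\F$ and $I\subset\R$ be open sets such that $(W_a,E)$ is admissible on $\OO\times I$. Closed orbits are taken with their prime period.

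Every closed orbit has a \emph{simple arc}: an embedded arc of its projection on which $q\ne0$ and $v\neq0$, and whose points are visited only once per period. To see this, consider a double point with $q\ne0$ and $v\neq0$. The two velocities are distinct and have equal length, so they are transverse or opposite. In the second case the two branches have different curvature vectors, by the Coriolis term in \eqref{eq:motion}. In both cases the intersection is isolated. A compact arc with $q\ne0$ and $v\ne0$ therefore contains only finitely many multiple points.

The next lemma is a standard transversality argument (compare \cite{Bernard}), adapted to rich families.

\begin{lemma}\label{lem:bumpy}
For fixed $E\in I$ and generic $a\in\OO$, every closed orbit on $\Sigma_a$ is non-degenerate and disjoint from $C$.
\end{lemma}

\begin{proof}
Let $x$ be a periodic point of period $S$ for the parameter $a$. Choose a transverse disc $\Pi\subset Y$ through $x$, which contains a neighborhood of $x$ in $C$ if $x\in C$. Let $P_a$ be the return map. We claim that $b\mapsto\partial_bP_a(x)$ maps $\F$ onto $T_x\Pi$.

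This derivative depends $C^1$-continuously on $V_b$. By (F1) we may therefore vary $K_a$ by an arbitrary smooth function $h(q)$, supported near a simple arc and away from $\pr x$. Writing $\phi^s$ for the flow, the resulting variation of the endpoint is $\int_0^Sd\phi^{S-s}X_h\,ds$. Suppose that these vectors do not span $T_x\Sigma_a/\R X_K$. Taking a symplectic orthogonal, we find a solution $\zeta(s)\in T\Sigma_a$ of the linearized equation, not parallel to $X_K$, with
\[
\int_0^Sdh(\zeta(s))\,ds=0\quad\text{for all such }h.
\]
Choosing $h$ to vanish on the arc, we see that the component $\delta q$ of $\zeta$ is tangent to the arc. Subtract a constant multiple of $X_K$ so that $\delta q=0$ at one interior point. At that point $\delta q'=|q|\,\delta v$ is parallel to $v$, while $\delta v\perp v$ by \eqref{eq:motion}. So $\zeta=0$, a contradiction. This proves the claim.

Choose $b_1,b_2\in\F$ whose images span $T_x\Pi$. There are a neighborhood $\V$ of $a$ and a compact neighborhood $\Pi'$ of $x$ in $\Pi$ on which the derivative of $P_{a'}(x')-x'$ in the directions $b_1,b_2$ has rank two. Apply Sard's theorem in each plane parallel to $b_1,b_2$. For almost all parameters of this plane in $\V$, the fixed points in $\Pi'$ are non-degenerate and avoid the curve $C$. This property is open, so it holds on an open dense subset of $\V$. Countably many of these neighborhoods cover the separable metric space of all triples $(a,x,S)$, and the lemma follows.
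\end{proof}

\begin{lemma}\label{lem:rational}
For generic $a\in\OO$, every point on a closed orbit with energy in $I\cap\Q$ is a limit of periodic initial conditions.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:bumpy} we need only consider non-degenerate orbits without collisions. Each continues uniquely to a family $\gamma_{a,E}$ of such orbits over an open set $\V\times J$, and countably many of these families contain them all. Let $T(a,E)$ be the period in the time $t$. If $T\in2\pi\Q$, then $e^{it}q(t)$ is a periodic solution of \eqref{eq:forced} of the required kind. So it suffices to show, for each interval $J'\subset J$ with rational endpoints, that the closed set of $a\in\V$ for which $T(a,\cdot)$ is constant on $J'$ has empty interior.

The action $\mathcal A=\oint p\cdot dq$ satisfies
\[
\partial_E\mathcal A=T,\qquad\partial_b\mathcal A=-\int V_b\,d\tau_E,
\]
where $\tau_E$ is the projection to $D$ of the measure $dt$ on $\gamma_{a,E}$. Suppose that $\partial_ET=0$ on an open set. Then $\int V_b\,d\tau_E$ is affine in $E$ there. By (F1), $2\tau_E=\tau_{E-\epsilon}+\tau_{E+\epsilon}$ for small $\epsilon$. The projections of $\gamma_{a,E\pm\epsilon}$ thus lie in that of $\gamma_{a,E}$. Being $C^1$-close to it, they traverse a simple arc once. Comparing densities on this arc gives
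\[
2\Omega^{-1/2}=(\Omega-\epsilon)^{-1/2}+(\Omega+\epsilon)^{-1/2},
\]
which contradicts strict convexity.
\end{proof}

\subsection{Proofs of the Theorems}

\begin{proof}[Proof of Theorem \ref{thm:kepler}]
The set $\{\Delta W(0)\ne-4\}$ is open and dense in $C^\infty(D)$. It is a countable union of open sets $\OO$ on which the number $E_*$ of Proposition \ref{prop:center} can be taken constant. By Corollary \ref{cor:dec}, for generic $W\in\OO$ the closed orbits are dense in $\Sigma_{W,E}$ for all rational $E<E_*$. These levels are dense in $\mathcal R(W,E_*)$, and Lemma \ref{lem:rational} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:r3bp}]
We have $\Delta W_0(0)=-m/(1+m)\ne-4$. By Proposition \ref{prop:center}, there are $E_*\le E_0$ and a neighborhood $\OO$ of $0$ in $\F_k$ on which $(W_\rho,E)$ is decomposable for $E<E_*$. By Appendix \ref{app:B}, $(W_0,E)$ is admissible for $E\le E_0$. As $[E_*,E_0]$ is compact, we can shrink $\OO$ so that the same holds for all $\rho\in\OO$. By Lemma \ref{lem:rational} it remains to prove the density statements for closed orbits on each rational energy level.

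(b) This is Corollary \ref{cor:dec}.

(c) Apply Propositions \ref{prop:loc} and \ref{prop:dr} to $N=\{G\le0\}$ and to $N=\{G\ge1/j\}$, $j\ge1$. The intersection of the given open set with an energy level is covered by the countably many closed sets $\Inv_\rho(N)$. By Baire's theorem, the union of their interiors is dense in it.

(a) As $m\to0$ we have $\ell-R\sim(m/3)^{1/3}$. Hence $W_0\to0$ uniformly on $D$ and in $C^\infty$ on $\{|q|\le0.9\}$, and $E_1(m)\to-\frac32$. For $m$ and then $\rho$ small, Proposition \ref{prop:center} therefore covers all energies below a number $E_{**}$ independent of $m$. We need only consider admissible energies in $[E_{**},-\frac54]$.

For these, the second formula of \eqref{eq:GV} is $1/r+O(1)$ near $r=0$, uniformly. So Proposition \ref{prop:dr}(ii) applies with some $r_0\in(0,0.1)$ independent of $m$ and $E$. We take it so small that $2|E_{**}|r_0^4<1$.

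Consider the part of $\Sigma$ where $\frac14r_0^2\le G\le\frac34r_0^2$. It lies in $\{|q|<0.9\}$, since $1/|q|\ge-E-G+W_\rho$. For $W=0$ it consists of ellipses whose eccentricities lie in a compact subset of $(0,1)$. In the Delaunay variables $(L,l,G,\theta)$ it is thus a graph
\[
L=\Lambda(G)+o(1),\qquad\Lambda(G)=\bigl(-2(E+G)\bigr)^{-1/2},
\]
where the error is small in every prescribed $C^n$-norm, uniformly in $E$. Here $\Lambda''>0$. As in Section \ref{sec:center}, the twist theorem applies on a sufficiently short fixed strip around $G=\frac12r_0^2$, once $m$ is less than an absolute constant $m_0$ and $\rho$ is small. It gives an invariant torus separating the two sides of the slab, and it does so for all nearby potentials too.

Every orbit therefore lies in $\{G\ge\frac14r_0^2\}$ or in $\{G\le r_0^2\}$. By Proposition \ref{prop:dr}, the pair $(W_\rho,E)$ is decomposable, and Corollary \ref{cor:dec} applies.
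\end{proof}

\appendix

\section{Invariant Measures from the Volume Property of Embedded Contact Homology}\label{app:A}

Let $(Y,\lambda)$ be a closed connected contact three-manifold, and write $\Vol(\lambda)=\int\lambda\wedge d\lambda$. Embedded contact homology provides functions $c_j\ge0$ of the forms $e^f\lambda$, and numbers $n_j\to\infty$, with the following properties; see \cite[Theorem 1.3]{CGHR} and \cite[Section 2]{Irie}.
\begin{itemize}
\item $c_j(e^f\lambda)\le e^{\max(f-g)}c_j(e^g\lambda)$.
\item $c_j(e^f\lambda)$ is a finite sum of periods of closed Reeb orbits of $e^f\lambda$.
\item $c_j(e^f\lambda)^2/n_j\to\Vol(e^f\lambda)$ as $j\to\infty$.
\end{itemize}

\begin{prop}\label{prop:A}
Let $B\subset Y$ be open, and let $\lambda_s=e^{f_s}\lambda$ be a smooth family defined for small $s$. Suppose that each $\lambda_s$ is a $C^\infty$-limit of forms $e^f\lambda$ with no closed Reeb orbit meeting $B$. If $\frac{d}{ds}\Vol(\lambda_s)>0$ at $s=0$, then the Reeb flow of $\lambda_0$ has an invariant probability measure $\mu$ with
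\[
\mu(B)=0,\qquad\int\partial_sf_s|_{s=0}\,d\mu\ge0.
\]
\end{prop}

As in \cite{MNS} and \cite{Irie2}, we differentiate $c_j$ along the family. The following variant of Sard's theorem lets us do so without assuming non-degeneracy.

\begin{lemma}\label{lem:sard}
Let $s,P,y$ be smooth functions on a manifold $X$, and let $c$ be a function on an open interval. Let $X_0$ be the set of points at which $dy=P\,ds$ and $y=c(s)$, and at which $c'(s)$ exists and differs from $P$. Then $s(X_0)$ has measure zero.
\end{lemma}

\begin{proof}
We use induction on $n=\dim X$, the case $n=0$ being trivial. By Sard's theorem we may discard the critical points of $s$. We then work in a cube, compactly contained in a chart in which $s$ is a coordinate. Put $\vartheta=dy-P\,ds$.

A zero of $\vartheta$ of finite order lies on one of the countably many hypersurfaces $\{g=0,\ dg\neq0\}$, where $g$ is a coefficient of $\vartheta$ or a partial derivative of one. The induction hypothesis applies to these hypersurfaces.

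At the other points of $X_0$ the form $\vartheta$ is flat. Let $X_i$, $i\ge1$, be the set of those among them for which
\[
|c(s')-c(s)-P\cdot(s'-s)|\ge|s'-s|/i\qquad\text{whenever }|s'-s|\le1/i.
\]
Every such point lies in some $X_i$. Take $x,x'\in X_i$ at distance $\delta$, and write $s=s(x)$, $s'=s(x')$. Integrating $\vartheta$ along the segment between them gives
\[
|c(s')-c(s)-P(x)(s'-s)|\le C_2\delta|s'-s|+C_2\delta^{n+1}.
\]
For small $\delta$ it follows that $|s'-s|\le2iC_2\delta^{n+1}$. Covering the cube by $O(\delta^{-n})$ cubes of diameter $\delta$, we see that $s(X_i)$ has outer measure $O(\delta)$, hence zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:A}]
The functions $c_j(\lambda_s)$ are Lipschitz in $s$. Each value $c_j(\lambda_s)$ is a sum of periods of closed orbits of $\lambda_s$ \emph{avoiding $B$}. Indeed, this holds for the approximating forms, with bounded total period and hence a bounded number of orbits, and it passes to the limit by the Arzel\`a--Ascoli theorem.

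Let $\epsilon>0$ be small, so that $\Vol(\lambda_\epsilon)>\Vol(\lambda_0)$. For large $j$ the function $c(s)=c_j(\lambda_s)$ satisfies $c(\epsilon)>c(0)$. Thus $c'>0$ on a subset of $(0,\epsilon)$ of positive measure.

Fix a Riemannian metric on $Y$. For $n\ge0$, let $X$ be the manifold of tuples $(s,x_1,T_1,\dots,x_n,T_n)$ such that the Reeb orbit segment of $\lambda_s$ of duration $T_i>0$ starting at $x_i$ ends within the injectivity radius of $x_i$. Close each segment to a loop $\gamma_i$ by the shortest geodesic, and set
\[
y=\sum_i\int_{\gamma_i}\lambda_s,\qquad P=\sum_i\int_{\gamma_i}\partial_s\lambda_s.
\]
These functions are smooth. Closed Reeb orbits are critical points of the action, so $dy=P\,ds$ wherever all the segments are closed.

Apply Lemma \ref{lem:sard} for all $n$. For almost every $s$, every collection of closed orbits with total period $c(s)$ has $P=c'(s)$. Hence for some $s\in(0,\epsilon)$ there is a closed orbit of $\lambda_s$ which avoids $B$ and on which $\partial_sf_s$ has positive average. Let $\epsilon\to0$, and take for $\mu$ a weak limit of the probability measures carried by these orbits.
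\end{proof}

\section{The Restricted Three-Body Problem with an Extended Primary}\label{app:B}

By \eqref{eq:moments}, the companion has mass $m$ and center of mass $(\ell,0,0)$, and it attracts the central primary exactly as a point mass would. The forces on the companion all point to the origin, and their resultant is parallel to the line of centers. Their torque about its center of mass therefore vanishes. Since $\rho$ is even in $y_3$, the vertical axis is a principal axis of inertia and the horizontal plane is invariant. Thus the two bodies can rotate rigidly together with angular velocity $1$. In the frame attached to the central primary, the massless particle then moves according to \eqref{eq:H} and \eqref{eq:Wrho}. The term linear in $q$ accounts for the acceleration of this frame.

For $\rho=0$, any $m>0$ and $E<E_1(m)$, Albers, Frauenfelder, van Koert and Paternain \cite[Section 5]{AFKP} prove three facts:
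\begin{itemize}
\item the effective potential $E-\Omega$ attains its minimum on $\partial D$ at the Lagrange point;
\item its radial derivative is positive for $0<|q|<R$;
\item $q\cdot\partial_qH_{W_0}>0$ on the part of $\{H_{W_0}=E\}$ over $D$.
\end{itemize}
In Levi-Civita variables the field $q\partial_q$ is $Z$. So $ZK=|q|\,q\cdot\partial_qH_{W_0}$ on $\Sigma\setminus C$, while $ZK=1$ on $C$. These facts thus show that $(W_0,E)$ is admissible.

The remaining point is a classical Runge-type argument.

\begin{lemma}\label{lem:rich}
The family $\rho\mapsto W_\rho$ on $\F_k$ is rich.
\end{lemma}

\begin{proof}
Each $W_\rho$ is analytic near $D$, which gives (F2). For (F1), let $T$ be a continuous functional on $C^1(D)$ which annihilates all $V_\rho$. By the Hahn--Banach theorem it suffices to show that $T$, regarded as a distribution on the plane, is supported at the origin.

The potential $\Psi(y)=\langle T,|\cdot-y|^{-1}\rangle$ is analytic on the connected set $\R^3\setminus D$. It is even in $y_3$ and tends to zero at infinity. On $\mathcal B$ it is orthogonal to $\F_k$. By \eqref{eq:moments},
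\[
\Psi(y)=P(y)+\frac{c\cdot y}{|y|^3}
\]
on $\mathcal B$, for a polynomial $P$ and a horizontal vector $c$. This identity extends to $\R^3\setminus D$, and the decay at infinity forces $P=0$.

The distribution $T'$ defined by $\langle T',f\rangle=\langle T,f\rangle-c\cdot\nabla f(0)$ therefore has zero potential in $\{y_3>0\}$. The $y_3$-derivative of this potential is $-2\pi$ times the Poisson extension of $T'$. Letting $y_3\to0$ gives $T'=0$, so $T$ is supported at the origin.
\end{proof}

\end{document}
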